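\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb,algorithm,algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\tb}{\tilde b}
\newcommand{\tq}{\tilde q}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title{Nash Social Welfare, XOS Valuations, and the Permanent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Anari, Oveis Gharan, Saberi and Singh used the permanent to approximate the Nash social welfare (NSW) within a factor $1/e$ for additive valuations. We achieve the same factor, up to $\eps$, for all XOS valuations, using demand and XOS queries. Earlier guarantees for this class were very small or unspecified constants, and polynomially many queries cannot beat $1-1/e$.

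The result rests on an inequality for independent rounding of the configuration LP. If each of the $n$ agents draws its own bundle and contested items are awarded by a suitably weighted lottery, then the expected product of the values is at least $e^{-n}$ times the LP bound. In the proof, a term of Gurvits's inequality that is discarded in the additive case pays for the contested items.
\end{abstract}

\section{Introduction}
Suppose that $m$ indivisible items are to be divided among $n$ agents, and that agent $i$ has value $v_i(S)$ for a set $S$ of items. The Nash social welfare of an allocation $A_1,\dots,A_n$ is
$$\Big(\prod_{i=1}^n v_i(A_i)\Big)^{1/n}.$$
We want to maximize it when the valuations are \emph{XOS}, that is, when each $v_i$ is a maximum of nonnegative additive functions. This class contains all additive and all monotone submodular valuations.

For additive valuations, the first constant factor is due to Cole and Gkatzelis \cite{CG15}. Anari, Oveis Gharan, Saberi and Singh \cite{AOSS17} obtained $1/e$ by independent rounding, which they analyzed with stable polynomials. Barman, Krishnamurthy and Vaish \cite{BKV18} reached $e^{-1/e}$, and Viswanathan \cite{Vis26} improved this by a small constant. For submodular valuations with value queries, the work of \cite{LV21,GHLVV23} was followed by the factor $1/(3.56+\eps)$ of Bei, Feng, Hu, Li and Zhang \cite{BFHLZ25}.

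For XOS valuations, value queries alone do not give a constant factor \cite{BBKS20}. With demand and XOS queries, Barman, Krishna, Kulkarni and Narang \cite{BKKN24} obtained $\Omega(n^{-53/54})$. They also showed that any constant above $1-1/e$ requires exponentially many queries. Dobzinski, Li, Rubinstein and Vondr\'ak \cite{DLRV24} gave the first constant, about $1/375{,}000$, for the larger class of subadditive valuations. Chen, Feng, Hu, Li and Zhang \cite{CFHLZ26} recently gave another constant-factor algorithm for that class, which extends to weighted agents. They also report a constant factor for XOS valuations due to Kulkarni, Murhekar, Rivkin and Khuller. Both of these are stated there without an explicit constant.

\subsection{Our Contributions}
We extend the main theorem of \cite{AOSS17} from additive to XOS valuations, with an arbitrarily small loss in the constant.

\begin{theorem}\label{thm:main}
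For every fixed $\eps>0$ there is a randomized polynomial time algorithm for XOS valuations, using demand and XOS queries, that with high probability finds an allocation whose Nash social welfare is at least $1/e-\eps$ times the optimum.
\end{theorem}

If the valuations are given as lists of additive functions, both kinds of query are easy to answer and no oracle is needed. For submodular valuations an XOS query can be answered from marginal values. So Theorem~\ref{thm:main} also improves on $1/3.56$ for submodular valuations when demand queries are available.

The difficulty beyond the additive case is that items cannot be rounded separately. An XOS agent may profit from only one of its fractional bundles, so it has to commit to one, and the chosen bundles overlap. The next theorem shows that this commitment costs nothing in the worst-case constant. It concerns the logarithmic configuration LP of Feng and Li \cite{FL24}. Clauses are defined in Section~\ref{sec:xos}.

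\begin{theorem}\label{thm:ineq}
Let $y_{i,S}\ge0$ satisfy $\sum_S y_{i,S}=1$ for each agent $i$ and $\sum_i\sum_{S\ni j}y_{i,S}\le 1$ for each item $j$. Suppose that each $S$ with $y_{i,S}>0$ is nonempty and has a clause $u^{i,S}$ for $v_i$ with positive entries. Put
$$q_j=\sum_i\sum_{S\ni j}y_{i,S}\,\frac{u^{i,S}_j}{v_i(S)}.$$
Let the agents draw bundles $S_i\sim y_i$ independently. Then give each item $j$, independently, to one of the agents $i$ with $j\in S_i$, with probability proportional to $\prod_{l\in S_i\setminus\{j\}}(1-q_l)$. The resulting allocation satisfies
$$\E\Big[\prod_{i=1}^n v_i(A_i)\Big]\ \ge\ e^{-n}\exp\Big(\sum_{i,S}y_{i,S}\ln v_i(S)\Big).$$
\end{theorem}

Positivity of the clauses is no restriction, since items with a zero entry can be deleted from a bundle. Hence the configuration LP has integrality gap at most $e$ for XOS valuations. For submodular valuations the previous bound was $3.45$, which also covers weighted agents \cite{BFHLZ25}.

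The base $e$ in Theorem~\ref{thm:ineq} is optimal. If $m=n$, every agent has $v_i(S)=|S|$, and $y_{i,\{j\}}=1/n$ for all $i,j$, then the left side is $n!/n^n$ and the right side is $e^{-n}$. We do not know whether Theorem~\ref{thm:main} is optimal: the range between $1/e$ and $1-1/e$ remains open. For additive valuations alone, the algorithms of \cite{BKV18,Vis26} have better factors than ours.

Several ingredients come from earlier work. From \cite{AOSS17} we take the expansion of the expected product over matchings, the padding argument in Lemma~\ref{lem:entropy}, and the derandomization by permanents. Drawing bundles independently and then resolving conflicts is standard for utilitarian welfare \cite{DNS10,Fei09}. Random matchings of maximum entropy were used for fair allocation in \cite{AS10}. The closest work is \cite{CFHLZ26}, which matches each agent to the best item of a bundle by such a matching and charges the damage to other bundles to the $n$ matched items. Our matching selects an item in proportion to its share of the bundle's value, and its entropy enters the objective. The new ingredients are the lottery weights, the cancellation in Section~\ref{sec:ineq}, and a relaxation that demand queries can solve with negligible loss.

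\section{Preliminaries}
We write $[n]=\{1,\dots,n\}$, $x(S)=\sum_{j\in S}x_j$, $0^0=1$ and $0\ln0=0$. Entropy is denoted by $H$ and relative entropy by $\KL$. Throughout, $\OPT$ is the maximum of the \emph{product} $\prod_i v_i(A_i)$. We use the following form of Jensen's inequality.

\begin{fact}\label{fact:jensen}
Let $g\ge0$ be a function on a finite set and let $\rho$ be a distribution supported where $g>0$. Then $\ln\sum_x g(x)\ge \E_\rho[\ln g]+H(\rho)$.
\end{fact}

\subsection{XOS Valuations}\label{sec:xos}
A \emph{clause} of a set $S$ for a valuation $v$ is a vector $u\in\R_{\ge0}^S$ with $u(S)=v(S)$ and $u(T)\le v(T)$ for all $T\subseteq S$. If $v$ is XOS then every set has a clause, and an \emph{XOS query} returns one. A \emph{demand query} takes prices $p\ge0$ and returns a set maximizing $v(S)-p(S)$. In statements about running time, values and clauses are integers whose bit length counts toward the input size.

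An XOS valuation is positive on a set exactly when it is positive on one of its items. A bipartite matching computation therefore decides whether $\OPT>0$. We assume that $\OPT>0$, so in particular $m\ge n$.

\subsection{Stable Polynomials}
We need Gurvits's inequality only for the simplest stable polynomials.

\begin{theorem}[\cite{Gur06}]\label{thm:gurvits}
Let $f(z_1,\dots,z_m)$ be a product of $m$ linear forms with nonnegative coefficients. The coefficient of $z_1\cdots z_m$ in $f$ is at least
$$\frac{m!}{m^m}\ \inf_{z>0}\frac{f(z)}{z_1\cdots z_m}.$$
\end{theorem}

\subsection{Random Matchings in Bipartite Graphs}
Let $G$ be a bipartite graph between the agents and the items. A \emph{matching} is an injective map $\sigma:[n]\to[m]$ along edges of $G$, and the items in its image are \emph{matched}. Given positive edge weights $w$, the \emph{Gibbs distribution} picks $\sigma$ with probability proportional to its weight $\prod_i w_{i,\sigma(i)}$. Its \emph{marginals} are the numbers $\P[\sigma(i)=j]$. Adding $m-n$ rows of ones to $w$ turns the total weight into a permanent, up to the factor $(m-n)!$. So the algorithm of Jerrum, Sinclair and Vigoda applies.

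\begin{theorem}[\cite{JSV04}]\label{thm:jsv}
In randomized time polynomial in the input size and $1/\eta$, one can estimate the total weight of all matchings within a factor $1+\eta$ with high probability, and sample from the Gibbs distribution within total variation distance $\eta$.
\end{theorem}

The following lemma is standard (see \cite{SV14}); the appendix contains a short proof.

\begin{lemma}\label{lem:fit}
Let $b\in\R_{\ge0}^{n\times m}$ have row sums $1$ and column sums at most $1$, and let $G$ be its support. For every $\delta>0$ there is a Gibbs distribution on $G$ whose marginals $\tb$ satisfy $\|\tb-b\|_1\le\delta$. Its weights can be found with high probability in time polynomial in the input size and $1/\delta$.
\end{lemma}

\section{Approximation Algorithm for XOS Valuations}
This section proves Theorems~\ref{thm:main} and~\ref{thm:ineq}, assuming one proposition that is proved in Section~\ref{sec:ineq}. We take $1/\eps$ to be a positive integer.

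\subsection{Mathematical Programming Relaxation}
Separation for the dual of the configuration LP requires maximizing $\ln v_i(S)-p(S)$, which is not a demand query. We therefore enlarge the LP by letting an agent claim part of its bundle at a reduced intensity.

A \emph{configuration} $c$ of agent $i$ consists of a nonempty set $S_c$, a clause $u_c$ of $S_c$ for $v_i$ with positive entries, a partition $S_c=L_c\cup D_c$, and an intensity $\kappa_c\in(0,1]$. The \emph{share} and the \emph{consumption} of an item $j\in S_c$ are
$$\beta_{c,j}=\frac{u_{c,j}}{v_i(S_c)},\qquad
a_{c,j}=\begin{cases}1 & j\in L_c,\\ \beta_{c,j}+\kappa_c & j\in D_c.\end{cases}$$
Both are zero outside $S_c$, and the shares sum to $1$. The value of the configuration is
$$\val(c)=\ln v_i(S_c)-\gamma(\kappa_c),\qquad\text{where }\gamma(\kappa)=\kappa-1-\ln\kappa\ge0.$$
Let $\mathcal C_i$ be the set of configurations of agent $i$. Our program, over finitely supported $y\ge0$, is
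\begin{equation}\label{lp}
\begin{aligned}
\max\quad &\val(y)=\sum_c y_c\val(c)\\
\text{s.t.}\quad &\sum_{c\in\mathcal C_i}y_c=1 &&\text{for all } i\in[n],\\
&\sum_c y_c\,a_{c,j}\le1 &&\text{for all } j\in[m].
\end{aligned}
\end{equation}
Restricting to $L_c=S_c$ and $\kappa_c=1$ gives the ordinary configuration LP, so the optimum is at least $\ln\OPT$.

\begin{lemma}\label{lem:solve}
In time $m^{O(1/\eps)}$ times a polynomial in the input size, one can find a feasible solution of \eqref{lp} with $\val(y)\ge\ln\OPT-5\eps n$.
\end{lemma}
\begin{proof}
We first show that, given an agent $i$ and prices $p\ge0$, one can find $c\in\mathcal C_i$ with
\begin{equation}\label{eq:sep}
\val(c)-\sum_j p_ja_{c,j}\ \ge\ \max_S\big(\ln v_i(S)-p(S)\big)-3\eps .
\end{equation}
Let $S^*$ attain the maximum, and let $\beta^*$ be its shares under some clause. Deleting $j$ from $S^*$ retains at least a $1-\beta_j^*$ fraction of the value. Hence $p_j\le-\ln(1-\beta^*_j)\le2\beta_j^*$ whenever $\beta_j^*\le 1/2$, which holds for all but at most one item of $S^*$. Call an item \emph{cheap} if its price is at most $\eps$. Then $S^*=L^*\cup D^*$, where $D^*$ consists of the cheap items of $S^*$ and $|L^*|\le1+2/\eps$.

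Put $\lambda^*=v_i(S^*)/(1+p(D^*))$, which lies in $[1/(1+m),\,v_i([m])]$. By enumeration we may assume that we know $L^*$ and a number $\lambda$ with $\lambda^*/(1+\eps)\le\lambda\le\lambda^*$. Make a demand query with price $0$ on $L^*$, price $\lambda p_j$ on each cheap item $j$, and a prohibitive price on all other items. The answer is a set $S=L\cup D$ with $L\subseteq L^*$ and $D$ cheap, and it satisfies
$$v_i(S)-\lambda p(D)\ \ge\ v_i(S^*)-\lambda p(D^*)\ \ge\ \lambda .$$
Obtain a clause of $S$ and delete the items on which it vanishes; the inequality is preserved. Let $\kappa=1/(1+\eps\lceil p(D)/\eps\rceil)$, so that $1/(1+\eps)\le\kappa(1+p(D))\le1$. The resulting configuration $c$ has
\begin{align*}
\val(c)-\sum_jp_ja_{c,j}
&=\ln\big(\kappa v_i(S)\big)+1-\kappa(1+p(D))-p(L)-\sum_{j\in D}\beta_{c,j}p_j\\
&\ge \ln\lambda-p(L^*)-2\eps\\
&\ge \ln v_i(S^*)-\ln(1+p(D^*))-p(L^*)-3\eps .
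\end{align*}
Since $\ln(1+x)\le x$, this gives \eqref{eq:sep}. The bit length of $c$ is polynomial and does not depend on $p$.

Now replace each $\val(c)$ by a rational $\val'(c)\in[\val(c)-\eps,\val(c)]$. For a number $T$, apply the ellipsoid method \cite{GLS88} to the system
$$p\ge0,\qquad \sum_iz_i+\sum_jp_j\le T,\qquad z_i+\sum_jp_ja_{c,j}\ge\val'(c)\quad(i\in[n],\ c\in\mathcal C_i).$$
At each point we test the last constraint only on the configurations produced by the enumeration above. If a point passes all tests, then $z_i\ge\ln v_i(S)-p(S)-4\eps$ for all $i$ and $S$. Summing over an optimal allocation gives $T\ge\ln\OPT-4\eps n$.

For any smaller $T$, the method therefore finds an infeasible subsystem of polynomial size. By LP duality, \eqref{lp} restricted to the configurations of this subsystem has value greater than $T$. We try all multiples $T$ of $\eps$ in $[-5n,\ \sum_i\ln v_i([m])]$ and keep the best solution.
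\end{proof}

\subsection{Randomized Algorithm I}
For a feasible $y$, define
$$b_{i,j}=\sum_{c\in\mathcal C_i}y_c\beta_{c,j},\qquad q_j=\sum_i b_{i,j}.$$
The rows of $b$ sum to $1$, and the item constraints say that
\begin{equation}\label{eq:slack}
\sum_cy_c\,(a_{c,j}-\beta_{c,j})\ \le\ 1-q_j .
\end{equation}
In particular $q_j\le1$. Algorithm~\ref{alg:one} rounds $y$.

\begin{algorithm}[h]
\caption{Independent rounding with a weighted lottery}\label{alg:one}
\begin{algorithmic}
\State Each agent $i$ independently draws $c_i\in\mathcal C_i$ according to $y$.
\State Agent $i$ bids $\kappa_{c_i}\prod_{l\in L_{c_i}\setminus\{j\}}(1-q_l)$ on each item $j\in S_{c_i}$.
\State Each item that received a bid goes, independently, to a bidder chosen in proportion to the bids.
\end{algorithmic}
\end{algorithm}

All bids are positive. Indeed, if $j\in S_c$, $l\in L_c\setminus\{j\}$ and $y_c>0$, then $\beta_{c,l}<1$, and so $q_l<1$ by \eqref{eq:slack}.

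It is convenient to analyze a perturbed lottery. For $0<\delta\le1/10$, put
$$r_j=\max\{1-q_j-\delta,\ \delta\},\qquad t_{c,j}=\kappa_c\prod_{l\in L_c\setminus\{j\}}r_l\quad(j\in S_c).$$
Given $\bc=(c_1,\dots,c_n)$, let $\pi_{i,j}(\bc)$ be the probability that agent $i$ wins item $j$ under the bids $t$. Let
\begin{equation}\label{eq:Z}
Z_\delta(\bc)=\sum_{\sigma}\prod_{i=1}^n u_{c_i,\sigma(i)}\,\pi_{i,\sigma(i)}(\bc),
\end{equation}
where the sum is over injective maps $\sigma$ with $\sigma(i)\in S_{c_i}$ for all $i$. Expanding the product, as in \cite{AOSS17}, shows that $Z_\delta(\bc)$ is the expectation of $\prod_iu_{c_i}(A_i)$ over the lottery. Since $u_{c_i}(A_i)\le v_i(A_i)$, we have $Z_\delta(\bc)\le\OPT$.

Let $\nu_0$ be the product distribution of $\bc$ in Algorithm~\ref{alg:one}. Most of its mass may lie where $Z_\delta=0$, so we compare it with a second distribution $\nu$, defined as follows. Take a Gibbs distribution $\mu$ on the support of $b$ whose marginals satisfy $\|\tb-b\|_1\le\delta$, as in Lemma~\ref{lem:fit}. Draw $\sigma\sim\mu$. Then, independently for each $i$, draw $c_i\in\mathcal C_i$ with
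\begin{equation}\label{eq:nu}
\P[c_i=c\mid\sigma]=\frac{y_c\,\beta_{c,\sigma(i)}}{b_{i,\sigma(i)}} .
\end{equation}
Let $\nu$ be the distribution of the resulting $\bc$. Note that $Z_\delta>0$ on the support of $\nu$.

Let $\Lambda\ge m$ be an upper bound on $|\ln v_i(S_c)|$ and $\ln(1/\kappa_c)$ over the support of $y$, and on $\ln(1/b_{i,j})$ over the support of $b$.

\begin{proposition}\label{prop:key}
With an absolute constant in the error term,
$$\E_\nu[\ln Z_\delta(\bc)]-\KL(\nu\|\nu_0)\ \ge\ \val(y)-n-O\big(\Lambda^2\delta\ln(1/\delta)\big).$$
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
By Fact~\ref{fact:jensen} with $g=\nu_0Z_\delta$, the left side of Proposition~\ref{prop:key} is at most $\ln\E_{\nu_0}[Z_\delta]$. As $\delta\to0$, the bids $t$ tend to the positive bids of Algorithm~\ref{alg:one}. Hence that algorithm satisfies $\E[\prod_iv_i(A_i)]\ge e^{\val(y)-n}$ for every feasible $y$. The theorem is the case in which $L_c=S_c$ and $\kappa_c=1$ for all $c$.
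\end{proof}

\subsection{Randomized Algorithm II}
The expectation in Theorem~\ref{thm:ineq} can be carried by an exponentially rare event. To succeed with high probability, we draw the configurations from $\nu$ and then derandomize the lottery.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compute $y$ by Lemma~\ref{lem:solve}. Its entries have polynomial bit length, so $\Lambda$ is polynomial in the input size. Choose an inverse polynomial $\delta$ for which the error term in Proposition~\ref{prop:key} is at most $\eps$, and compute $\mu$ by Lemma~\ref{lem:fit}.

Under $\nu$, the random variable $X=\ln\OPT-\ln Z_\delta(\bc)$ is nonnegative. Since $\KL\ge0$, its mean is at most $(1+6\eps)n$. Markov's inequality gives
$$\P_\nu\big[X\le(1+7\eps)n\big]\ \ge\ \frac{\eps}{1+7\eps}\ \ge\ \frac{\eps}{8}.$$
By Theorem~\ref{thm:jsv} and \eqref{eq:nu}, we can sample from $\nu$ within total variation distance $\eps/16$. Among polynomially many samples, with high probability some $\bc$ has $Z_\delta(\bc)\ge e^{-(1+7\eps)n}\OPT$.

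For each sample we fix the winners of the lottery one item at a time, following \cite{AOSS17}. At every stage, the conditional expectation of $\prod_iu_{c_i}(A_i)$ has the form \eqref{eq:Z}, with the columns of $\pi$ for the decided items replaced by unit vectors. It is thus a total weight of matchings, and Theorem~\ref{thm:jsv} estimates it within a factor $e^{\eps/(2m)}$. Some winner of the next item does not decrease the conditional expectation. Choosing the winner with the largest estimate therefore loses at most a factor $e^{\eps/m}$, and we end with $\prod_iv_i(A_i)\ge e^{-\eps}Z_\delta(\bc)$. Items without a bid are assigned arbitrarily.

The best allocation found has product at least $e^{-(1+8\eps)n}\OPT$. Taking $n$-th roots and rescaling $\eps$ finishes the proof.
\end{proof}

\section{An Extension of the Permanent Bound to Random Bundles}\label{sec:ineq}
It remains to prove Proposition~\ref{prop:key}. Let $w$ be the weights of $\mu$, and let $\tq_j=\sum_i\tb_{i,j}$ be the probability that item $j$ is matched. The proof compares two quantities. Lemma~\ref{lem:entropy} shows that the entropy of $\mu$ exceeds the usual $e^{-n}$ estimate by $-\sum_j(1-\tq_j)\ln(1-\tq_j)$. Lemmas~\ref{lem:cond} and~\ref{lem:bids} are then used to show that the lottery costs no more than this amount, apart from the terms $\gamma(\kappa_c)$ already charged in \eqref{lp}.

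The first lemma is a known Bethe-type bound; see \cite{AO17} for a much more general statement. We derive it by the padding argument of \cite{AOSS17}, keeping the dependence on $\tq$.

\begin{lemma}\label{lem:entropy}
We have
$$H(\mu)\ \ge\ -\sum_{i,j}\tb_{i,j}\ln\tb_{i,j}-n-\sum_j(1-\tq_j)\ln(1-\tq_j).$$
\end{lemma}
\begin{proof}
Let $W$ be the total weight of all matchings, so that $H(\mu)=\ln W-\sum\tb_{i,j}\ln w_{i,j}$. Consider
$$f(z)=\Big(\sum_jz_j\Big)^{m-n}\prod_{i=1}^n\sum_jw_{i,j}z_j .$$
The coefficient of $z_1\cdots z_m$ in $f$ is $(m-n)!\,W$. Since $\sum_j\tb_{i,j}=1$ and $\sum_j(1-\tq_j)=m-n$, weighted AM--GM gives
$$\sum_jw_{i,j}z_j\ge\prod_j\Big(\frac{w_{i,j}z_j}{\tb_{i,j}}\Big)^{\tb_{i,j}},\qquad
\Big(\sum_jz_j\Big)^{m-n}\ge(m-n)^{m-n}\prod_j\Big(\frac{z_j}{1-\tq_j}\Big)^{1-\tq_j},$$
where factors with exponent zero are omitted. In the product of these bounds, each $z_j$ has exponent $1$. Theorem~\ref{thm:gurvits} now yields
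$$W\ \ge\ \frac{m!\,(m-n)^{m-n}}{m^m\,(m-n)!}\ \prod_{i,j}\Big(\frac{w_{i,j}}{\tb_{i,j}}\Big)^{\tb_{i,j}}\prod_j(1-\tq_j)^{-(1-\tq_j)} .$$
The leading fraction equals $\prod_{k=m-n}^{m-1}\big(\frac{k}{k+1}\big)^k$, which is at least $e^{-n}$. Take logarithms.
\end{proof}

Next we bound how much conditioning on one edge can raise the probability that other items are matched. The proof uses the classical path-switching argument for matchings (cf.\ \cite{HL72}).

\begin{lemma}\label{lem:cond}
Fix an agent $k$ and an item $h$ with $\tb_{k,h}>0$. Let $s_j=\P_\mu[j\text{ is matched}\mid\sigma(k)=h]$. Then
\begin{enumerate}
\item[(a)] $(1-\tq_h)\,s_j\le\tq_j$ for every $j\ne h$;
\item[(b)] there are numbers $d_j\ge0$ with $s_j\le\tq_j+d_j$ for every $j\neq h$ and $\sum_{j\ne h}d_j\le\tq_h$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a set $Y$ of agents and items, let $W(Y)$ be the total weight of the matchings that avoid $Y$ and cover all agents outside $Y$. We claim that, for $j\neq h$ in the second inequality,
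\begin{equation}\label{eq:switch}
W(j)\,W(k)\le W(k,j)\,W(\emptyset),\qquad W(k,j,h)\,W(k)\le W(k,h)\,W(k,j).
\end{equation}

For the first inequality, let $M_1$ and $M_2$ be counted by $W(j)$ and $W(k)$. The component of $k$ in $M_1\triangle M_2$ is a path starting at $k$ and ending at an item. Every item on it is covered by $M_1$, so $j$ is not on it. Exchanging the edges of $M_1$ and $M_2$ along the path gives a pair counted by $W(k,j)$ and $W(\emptyset)$.

For the second, let $M_1$ and $M_2$ be counted by $W(k,j,h)$ and $W(k)$. The component of $j$ in $M_1\triangle M_2$ is a path starting at $j$ and ending at an item, possibly with no edges. Every other item on it is covered by $M_1$, so $h$ is not on it. Exchanging along the path gives a pair counted by $W(k,h)$ and $W(k,j)$.

Both maps preserve the product of the weights. They are injective because repeating the exchange undoes it. This proves \eqref{eq:switch}.

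Let $\mu'$ be the Gibbs distribution with agent $k$ deleted, and let $q'_j=1-W(k,j)/W(k)$ be the probability that $j$ is matched under $\mu'$. We also have
$$\tq_j=1-\frac{W(j)}{W(\emptyset)},\qquad s_j=1-\frac{W(k,j,h)}{W(k,h)}\quad(j\ne h).$$
So \eqref{eq:switch} says that $q'_j\le\tq_j$ for all $j$, and $q'_j\le s_j$ for $j\ne h$.

For $j\ne h$, the number $s_j$ is the probability under $\mu'$ that $j$ is matched, given that $h$ is not. Hence $(1-q'_h)s_j\le q'_j$, and (a) follows. For (b), take $d_j=s_j-q'_j$. Since $\sum_{j\ne h}s_j=n-1=\sum_jq'_j$, we get $\sum_{j\ne h}d_j=q'_h\le\tq_h$.
\end{proof}

The bids were chosen to make the following lemma true. It bounds the expected amount that one agent bids on matched items.

\begin{lemma}\label{lem:bids}
Let $c\in\mathcal C_k$ have $y_c>0$, let $h\in S_c$, and let $s$ be as in Lemma~\ref{lem:cond}, so that $s_h=1$. Then
$$\sum_{j\in S_c}t_{c,j}\,s_j\ \le\ \kappa_c\big(1+\tq(D_c)+m\delta\big).$$
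\end{lemma}
\begin{proof}
Write $L=L_c$, $D=D_c$ and $r^T=\prod_{l\in T}r_l$. We must bound $\Sigma=\sum_{j\in S_c}r^{L\setminus\{j\}}s_j$.

Since $|\tq_j-q_j|\le\delta$, every item has either $r_j=\delta$ or $r_j\le1-\tq_j$. In both cases $\tq_j\le1-r_j+\delta$. Consequently, every set $T$ of items satisfies
\begin{equation}\label{eq:atmostone}
r^T+\sum_{j\in T}r^{T\setminus\{j\}}\,\tq_j\ \le\ r^T+\sum_{j\in T}r^{T\setminus\{j\}}(1-r_j)+m\delta\ \le\ 1+m\delta .
\end{equation}
The last step holds because the terms before $m\delta$ give the probability of at most one failure in independent trials with success probabilities $r_j$. There are three cases.

If $h\in L$ and $r_h=\delta$, then every term of $\Sigma$ with $j\ne h$ contains the factor $\delta$. So $\Sigma\le1+m\delta$.

If $h\in L$ and $r_h\le1-\tq_h$, then $r_hs_j\le\tq_j$ for $j\ne h$ by Lemma~\ref{lem:cond}(a). With $T=L\setminus\{h\}$,
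$$\Sigma\ \le\ r^T+\sum_{j\in T}r^{T\setminus\{j\}}\,\tq_j+\tq(D).$$

If $h\in D$, then Lemma~\ref{lem:cond}(b) and the bounds $r_l\le1$ give
$$\Sigma\ \le\ r^L+\sum_{j\in L}r^{L\setminus\{j\}}\,\tq_j+\tq(D\setminus\{h\})+\tq_h .$$
In the last two cases, \eqref{eq:atmostone} gives $\Sigma\le1+\tq(D)+m\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
All expectations refer to the joint distribution of $(\sigma,\bc)$ in \eqref{eq:nu}. We write $\xi$ for any quantity that is $O(\Lambda^2\delta\ln(1/\delta))$; its value may change from line to line.

For $c\in\mathcal C_i$ and $h\in S_c$, we have $\P[c_i=c,\ \sigma(i)=h]=y_c\beta_{c,h}\,\tb_{i,h}/b_{i,h}$. Since $\|\tb-b\|_1\le\delta$, every function $F$ satisfies
\begin{equation}\label{eq:transfer}
\Big|\sum_i\E\big[F(c_i,\sigma(i))\big]-\sum_{c,h}y_c\beta_{c,h}F(c,h)\Big|\ \le\ \delta\max|F| ,
\end{equation}
where the maximum is over pairs with $y_c\beta_{c,h}>0$.

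\medskip\noindent\emph{Separating the entropy from the lottery.}
Apply Fact~\ref{fact:jensen} to the sum \eqref{eq:Z}, using the conditional distribution of $\sigma$ given $\bc$. Averaging over $\bc$,
$$\E[\ln Z_\delta(\bc)]\ \ge\ H(\sigma\mid\bc)+\sum_i\E\big[\ln u_{c_i,\sigma(i)}\big]-C,
\qquad\text{where } C=-\sum_i\E\big[\ln\pi_{i,\sigma(i)}(\bc)\big].$$
We have $H(\sigma\mid\bc)=H(\mu)+H(\bc\mid\sigma)-H(\bc)$, with
$$H(\bc\mid\sigma)=\sum_i\E\Big[\ln\frac{b_{i,\sigma(i)}}{y_{c_i}\beta_{c_i,\sigma(i)}}\Big],\qquad
H(\bc)=\sum_i\E\Big[\ln\frac1{y_{c_i}}\Big]-\KL(\nu\|\nu_0).$$
Since $u_{c,h}/\beta_{c,h}=v_i(S_c)$, these combine to give
$$\E[\ln Z_\delta(\bc)]-\KL(\nu\|\nu_0)\ \ge\ \sum_i\E\big[\ln v_i(S_{c_i})\big]+H(\mu)+\sum_{i,j}\tb_{i,j}\ln b_{i,j}-C .$$
Whenever $\tb_{i,j}>b_{i,j}$, we have $\tb_{i,j}\ln(\tb_{i,j}/b_{i,j})\le(\tb_{i,j}-b_{i,j})(\Lambda+1)$. Hence $\sum\tb_{i,j}\ln(\tb_{i,j}/b_{i,j})\le\xi$. Using Lemma~\ref{lem:entropy} and \eqref{eq:transfer}, we obtain
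\begin{equation}\label{eq:half}
\E[\ln Z_\delta(\bc)]-\KL(\nu\|\nu_0)\ \ge\ \sum_i\sum_{c\in\mathcal C_i}y_c\ln v_i(S_c)-n-\sum_j(1-\tq_j)\ln(1-\tq_j)-C-\xi .
\end{equation}

\medskip\noindent\emph{The cost of the lottery.}
Let $B_j$ be the total bid on item $j$, and put $P_j=\ln(1/r_j)\in[0,\ln(1/\delta)]$. From $\pi_{i,j}=t_{c_i,j}/B_j$ and $\ln B\le B-1$, we get
$$-\ln\pi_{i,\sigma(i)}\ \le\ B_{\sigma(i)}-1-\ln\kappa_{c_i}+\sum_{l\in L_{c_i}\setminus\{\sigma(i)\}}P_l .$$
The sum $\sum_iB_{\sigma(i)}$ is the total bid on matched items. Grouping it by bidder,
$$\sum_iB_{\sigma(i)}=\sum_k\sum_{j\in S_{c_k}}t_{c_k,j}\,\mathbf 1[j\text{ is matched}].$$
Given $\sigma(k)$, the configuration $c_k$ is independent of the rest of $\sigma$. So Lemma~\ref{lem:bids} bounds the expectation of the $k$-th term conditioned on $(c_k,\sigma(k))$. Therefore $C\le\sum_i\E[F(c_i,\sigma(i))]+nm\delta$, where
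$$F(c,h)=\gamma(\kappa_c)+\kappa_c\,\tq(D_c)+\sum_{l\in L_c\setminus\{h\}}P_l .$$
Recall that $\tq_j\le1-r_j+\delta$, which is at most $P_j+\delta$. By \eqref{eq:transfer}, the definition of $a_{c,j}$, and \eqref{eq:slack},
\begin{align*}
C&\le\sum_cy_c\Big(\gamma(\kappa_c)+\kappa_c\sum_{j\in D_c}P_j+\sum_{j\in L_c}(1-\beta_{c,j})P_j\Big)+\xi\\
&=\sum_cy_c\gamma(\kappa_c)+\sum_jP_j\sum_cy_c(a_{c,j}-\beta_{c,j})+\xi\\
&\le\sum_cy_c\gamma(\kappa_c)+\sum_j(1-q_j)P_j+\xi .
\end{align*}
Finally, $r_j$ is within $\delta$ of $1-q_j$ and within $2\delta$ of $1-\tq_j$. On an interval of length $\eta\le1/e$ in $[0,1]$, the function $x\ln x$ varies by at most $\eta\ln(1/\eta)$. It follows that
$$C\ \le\ \sum_cy_c\gamma(\kappa_c)-\sum_j(1-\tq_j)\ln(1-\tq_j)+\xi .$$
When this is substituted into \eqref{eq:half}, the terms in $\tq$ cancel, leaving $\val(y)-n-\xi$.
\end{proof}

\appendix
\section{Fitting the Marginals}
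\begin{proof}[Proof of Lemma~\ref{lem:fit}]
Let $\mathbf 1_\sigma$ be the edge indicator vector of a matching $\sigma$. For a vector $x$ indexed by the edges of $G$, put
$$\Phi(x)=\ln\sum_\sigma e^{\langle x,\mathbf 1_\sigma\rangle}-\langle x,b\rangle .$$
By integrality of the bipartite matching polytope, $b$ is a convex combination of the vectors $\mathbf 1_\sigma$. Hence $\Phi\ge0$. Also $\Phi(0)\le n\ln m$.

The gradient of $\Phi$ is $\tb-b$, where $\tb$ is the vector of marginals for the weights $e^{x}$. The Hessian is the covariance matrix of $\mathbf 1_\sigma$, whose norm is at most $n$ because $\|\mathbf 1_\sigma\|_2^2=n$.

Let $\eta=\delta/(8m)$ and start from $x=0$. In each step, use Theorem~\ref{thm:jsv} to obtain a vector $g$ with $\|g-\nabla\Phi(x)\|_2\le\eta$. If $\|g\|_2>3\eta$, replace $x$ by $x-g/n$. This lowers $\Phi$ by at least
$$\frac1n\Big(\frac{\|g\|_2^2}{2}-\eta\|g\|_2\Big)\ \ge\ \frac{\eta^2}{n}.$$
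So after at most $n^2\ln m/\eta^2$ steps we reach a point with $\|\nabla\Phi(x)\|_2\le4\eta$. There, $\|\tb-b\|_1\le4\eta\sqrt{nm}\le\delta/2$.

The entries of $x$ remain polynomially bounded throughout. The weights $e^x$ can therefore be rounded to rationals of polynomial bit length, with an effect on the marginals that is within the error allowed at each step and at most $\delta/2$ at the end.
\end{proof}

\end{document}
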